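\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{remark}
\newtheorem{remark}[thm]{REMARK}
\numberwithin{equation}{section}

\begin{document}

\title{The Wulff Construction for Droplets\\[5pt]
in the Spin-$1/2$ XXZ Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Wulff construction for the quantum XXZ ferromagnet in every
dimension $d\geq2$ and for every anisotropy $\Delta>1$, both at low temperature
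and in the ground state. The magnetization profile obeys a large deviation
principle of surface order. At fixed magnetization, a small fraction of the
minority phase condenses into one droplet with the Wulff shape. In the ground
state this shape tends to a cube as $\Delta\to\infty$ and to a ball as
$\Delta\to1$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns droplets in the ferromagnetic spin-$1/2$ XXZ model in two
or more dimensions. The model has two ordered phases, magnetized up and down
along the third axis, and it conserves the total magnetization. When the
magnetization is fixed between the values of the two phases, one expects the
minority phase to gather into a drop. We ask what this drop costs and what shape
it has. The Hamiltonian is
$$
H=2\sum_{\{x,y\}:\,|x-y|=1}\Big[\frac14-S^3_xS^3_y
-\frac1\Delta\big(S^1_xS^1_y+S^2_xS^2_y\big)\Big],\qquad 1<\Delta<\infty .
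$$

For the chain, the droplet states were identified by Nachtergaele and Starr
\cite{NS}. Nachtergaele, Spitzer and Starr \cite{NSS} then computed the energy of
a droplet of $n$ spins. In our normalization it is $2\alpha(1-q^n)/(1+q^n)$,
where $\Delta=(q+q^{-1})/2$ with $q<1$, and $\alpha=\sqrt{1-\Delta^{-2}}$. For
$d\geq2$ there is no Bethe Ansatz, and much less is known. Kennedy \cite{Ke}
proved long range order at low temperature for all $\Delta>1$. There are explicit
ground states with a diagonal interface \cite{ASW,GW}, whose excitations were
studied in \cite{BCNS,CM}. Interfaces parallel to a coordinate plane were treated
perturbatively in \cite{BCF}. Fischbacher and Stolz \cite{FS} related the bottom
of the spectrum to the edge-isoperimetric problem. The large deviation theorems
of \cite{LR,NR} for quantum spins are of volume order, and so do not see
interfaces.

For the classical Ising model the answer is the Wulff construction. It was proved
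for $d=2$ at low temperature by Dobrushin, Koteck\'y and Shlosman \cite{DKS}, and
for $d\geq3$ by Bodineau \cite{Bo} and by Cerf and Pisztora \cite{CP}. To our
knowledge no such theorem has been available for a quantum Heisenberg model, even
at zero temperature.

In words, our results are these. For each $\Delta>1$ and each sufficiently low
temperature, including zero, there is a surface tension in every direction, and
it defines a norm. The cost of a magnetization profile is the integral of this
norm over the phase boundary. In a sector of fixed magnetization the droplet
minimizes that cost. The precise statements are in Section \ref{sec:main}.

The outline of the proof is that of the $L^1$ theory of phase separation
\cite{ABCP,Bo,CP,BIV,BP}. From there we take the use of sets of finite perimeter,
the choice of a good section, and the covering argument. The Peierls estimate is
a variant of the one in \cite{Ke}. Two things are different here. First, the
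monotonicity of the random cluster model is not available. Second, the
conservation law obstructs local surgery in the path integral. An interface may
carry a current of spin in imaginary time, and a piece cut out of it then cannot
be closed up by a local change. We therefore define the surface tension through
\emph{open} pieces, which exchange spin with reservoirs at a few boundary sites.
Such pieces can be cut and glued freely. After gluing, all the reservoirs are
removed at once by an operator inequality for the full trace.

\section{Set-up and main results}\label{sec:main}

\subsection{The Hamiltonian and the Wulff problem}

Fix $d\geq2$ and $\lambda=1/\Delta\in(0,1)$. We work in the basis of
configurations $\sigma$, where $\sigma_x=\pm1$ is the eigenvalue of $2S^3_x$. An
edge $e=\{x,y\}$ is \emph{unsatisfied} if $\sigma_x\neq\sigma_y$. Let $P_e$ be the
projection onto this event, and let $X_e=S^+_xS^-_y+S^-_xS^+_y$. The interaction
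is $h_e=P_e-\lambda X_e$, and
\begin{equation}\label{eq:h}
(1-\lambda)P_e\leq h_e\leq2P_e .
\end{equation}
We write $H_\Lambda$ for the sum of $h_e$ over the edges within
$\Lambda\subset\Z^d$, and $H_N$ for the Hamiltonian on the torus $(\Z/N\Z)^d$. Let
$Z_N=\Tr e^{-\beta H_N}$, and let $Z_N(n)$ be the trace over the sector with $n$
down spins. A measurement of all the $\sigma_x$ in the Gibbs state has the law
$$
\mu_N(\sigma)=Z_N^{-1}\langle\sigma|e^{-\beta H_N}|\sigma\rangle .
$$
Conditioning on $n$ down spins gives the law $\mu_{N,n}$ for the canonical
state. Let $E_N(n)$ and $E(n)$ be the bottom of the spectrum in the sector with
$n$ down spins, on the torus and on $\Z^d$ respectively.

We identify a configuration with its profile $y\mapsto\sigma_{\lfloor Ny\rfloor}$
on $\T=\R^d/\Z^d$. Profiles lie in the unit ball $\Omega$ of $L^\infty(\T)$,
which is compact for the metric
$$
\dist(u,u')=\sum_{k\geq1}2^{-k}\Big|\int(u-u')g_k\Big| .
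$$
Here $(g_k)$ is dense in the unit ball of $C(\T)$.

For a set $A$ of finite perimeter $\Per(A)$, let $\partial^*A$ be the reduced
boundary and $\nu_A$ the outer normal. Let $\chi_A$ be $-1$ on $A$ and $+1$
elsewhere. Given a function $\tau$ on unit vectors, put
$$
\F_\tau(A)=\int_{\partial^*A}\tau(\nu_A)\,d\mathcal H^{d-1},\qquad
\W_\tau=\{y:\ y\cdot\nu\leq\tau(\nu)\text{ for all }\nu\}.
$$
If $\tau$ is a norm, the Wulff theorem \cite{Ta,FM} says that every
$A\subset\R^d$ of finite volume satisfies
\begin{equation}\label{eq:wulff}
\F_\tau(A)\geq w_\tau|A|^{1-1/d},\qquad w_\tau=d\,|\W_\tau|^{1/d},
\end{equation}
with equality exactly for the translates of dilates of $\W_\tau$. Let $f_\tau(v)$
be the minimum of $\F_\tau(A)$ over $A\subset\T$ with $|A|=v$. Let
$\mathcal D_\tau(v)$ be the set of $\chi_A$ for which it is attained. There is
$v_0>0$ such that, for $v\leq v_0$, we have $f_\tau(v)=w_\tau v^{1-1/d}$ and the
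minimizers are the translates of the Wulff shape of volume $v$. A proof of this
geometric fact is included as Lemma \ref{lem:torus}.

\subsection{Droplets at positive temperature}

\begin{thm}\label{thm:ldp}
For each $d\geq2$ and $\Delta>1$ there is $\beta_0$ such that the following holds
for $\beta\geq\beta_0$. There are $m^*>0$ and a norm $\tau=\tau_\beta$ for which
the measures $\mu_N$ satisfy the large deviation principle on $\Omega$, with
speed $\beta N^{d-1}$ and rate function
\begin{equation}\label{eq:rate}
\I(u)=\begin{cases}\F_\tau(A)&\text{if $u=m^*\chi_A$ and $\Per(A)<\infty$},\\
+\infty&\text{otherwise.}\end{cases}
\end{equation}
\end{thm}

In particular $m^*$ is the spontaneous magnetization. The next theorem is the
Wulff construction.

\begin{thm}\label{thm:can}
Let $\beta\geq\beta_0$, $0<v<1$, and $n/N^d\to(1-m^*)/2+m^*v$. Then
$$
\lim_{N\to\infty}-\frac1{\beta N^{d-1}}\log\frac{Z_N(n)}{Z_N}=f_\tau(v).
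$$
For each $\epsilon>0$ there is $c>0$ such that, for large $N$,
$$
\mu_{N,n}\big(\dist(\sigma,m^*\mathcal D_\tau(v))\geq\epsilon\big)
\leq e^{-cN^{d-1}} .
$$
Thus for $v\leq v_0$ the minority phase forms one droplet of shape $\W_\tau$.
\end{thm}

\subsection{Droplets in the ground state}

\begin{thm}\label{thm:gs}
For each $d\geq2$ and $\Delta>1$ there is a norm $\tau=\tau_\infty$ such that
$$
\lim_{n\to\infty}\frac{E(n)}{n^{1-1/d}}=d\,|\W_\tau|^{1/d}.
$$
If $n/N^d\to v\in(0,1)$, then $E_N(n)/N^{d-1}\to f_\tau(v)$. Moreover, for any
unit vectors $\psi_N$ in these sectors with energy $E_N(n)+o(N^{d-1})$, we have
$\dist(\sigma,\mathcal D_\tau(v))\to0$ in probability under $|\psi_N(\sigma)|^2$.
\end{thm}

\begin{thm}\label{thm:tau}
With $\alpha=\sqrt{1-\Delta^{-2}}$, one has
$\alpha|\nu|_1\leq\tau_\infty(\nu)\leq|\nu|_1$. The lower bound is attained for
$\nu$ parallel to $(\pm1,\dots,\pm1)$. As $\Delta\to1$, uniformly in unit vectors
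$\nu$,
$$
\tau_\infty(\nu)=\sqrt{2d(\Delta-1)}\,\big(1+O(\sqrt{\Delta-1})\big).
$$
\end{thm}

\begin{remark}
The ground state Wulff shape therefore lies between the cubes
$[-\alpha,\alpha]^d$ and $[-1,1]^d$, and its boundary passes through the vertices
of the smaller one. Near the isotropic point it is almost a ball, like the magnon
drops of the classical Landau--Lifshitz theory \cite{KIK}.
\end{remark}

\begin{remark}
No lower bound on $\Delta-1$ is needed, but $\beta_0$ depends on $\Delta$. We do
not reach the critical temperature, and we say nothing about the microscopic
fluctuations of the droplet boundary.
\end{remark}

Below, $C$ and $c$ are positive constants which do not depend on $N$, and $C_d$
depends only on $d$. Distances on the lattice are taken in $\ell^\infty$.

\section{Contours at low temperature}

In this section we write the Gibbs state as a gas of contours, and describe the
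two pure phases.

\subsection{Set-up}

Let $\Lambda$ be the torus or a finite subset of $\Z^d$, and let
$B\subset\Lambda$. We attach a reservoir to each site of $B$ by putting
$$
H^B_\Lambda=H_\Lambda-2d\sum_{x\in B}(S^+_x+S^-_x).
$$
Unless a set $B$ is named, it is empty. A \emph{history} is a piecewise constant,
$\beta$-periodic path $t\mapsto\sigma(t)$ of configurations. Each jump either
exchanges the spins on an unsatisfied edge, or flips the spin at one site of $B$.
Let $\eta(t)$ be the set of unsatisfied edges. Histories with $J$ exchanges and
$J'$ flips carry the measure
$$
dw=\lambda^J(2d)^{J'}\exp\Big(-\int_0^\beta|\eta(t)|\,dt\Big)\,
dt_1\cdots dt_{J+J'} .
$$
For any diagonal operator $V$, the Dyson series gives
\begin{equation}\label{eq:dyson}
\Tr e^{-\beta(H^B_\Lambda+V)}=\int\exp\Big(-\int_0^\beta V(\sigma(t))\,dt\Big)dw .
\end{equation}
On the torus, $\mu_N$ is the law of $\sigma(0)$ under $\mathbb P=w/Z_N$.

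The edges of $\E=\bigcup_t\eta(t)$ are called \emph{excited}. Two edges are
\emph{adjacent} if they have end points at distance at most $1$. A
\emph{contour} is a connected component $\gamma$ of $\E$, together with the motion
of $\eta$ on it.

Let $\gamma$ have diameter at most $N/4$ and no end point in $B$, and regard it as
a subset of $\Z^d$. The edges of a plaquette are adjacent, so $\eta(t)\cap\gamma$
contains an even number of them. Hence $\eta(t)\cap\gamma$ is the set of
unsatisfied edges of a unique configuration $s^\gamma(t)$ which is $+1$ outside
the smallest box containing $\gamma$. All the edges involved in one jump are
adjacent, so $s^\gamma$ is a history. The product $\sigma s^\gamma$ is a history
with the same contours as $\sigma$, except $\gamma$. We call this \emph{erasing}
$\gamma$. Conversely, we may insert any such contour which is not adjacent to
$\E$. The measure $w$ factorizes under these operations. We write $z(\gamma)$ for
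the total weight of the histories $s^\gamma$ with given support $\gamma$.

\subsection{The Peierls estimate}

We need an estimate which survives cutting. Let $T\subset D$ be finite sets of
edges. Prescribe finitely many times, and for each of them a subset of $T$. A
\emph{record} on $D$ is a $\beta$-periodic path $\eta(t)\subset D$ with two kinds
of moves. At a prescribed time, the edges of the prescribed set are toggled. At
a jump across an edge $e\in\eta$, the other edges of $D$ which share an end point
with $e$ are toggled. Records with $J$ jumps carry the measure
$dw=\lambda^Je^{-\int|\eta|}dt_1\cdots dt_J$, and again $\E=\bigcup_t\eta(t)$.

\begin{lemma}\label{lem:peierls}
There are $\kappa\in(0,1/4]$ and $L,C<\infty$, depending on $d$ and $\Delta$, with
the following properties.
\begin{enumerate}
\item[(a)] $\sum_{\gamma\ni e}z(\gamma)e^{2\kappa|\gamma|}\to0$ as
$\beta\to\infty$.
\item[(b)] Let $K\geq L$ and let $\beta$ be large. Consider the records in which
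each component of $\E$ meets $T$ or has more than $K$ edges. Uniformly in the
prescribed moves, the integral over these records satisfies
$$
\int e^{\kappa|\E|}\,dw\leq\exp\big(C|T|+|D|e^{-\kappa K}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda'=(1+\lambda)/2$, and choose $\kappa$ with
$\lambda e^{16d\kappa}\leq\lambda'$. Put $\epsilon=e^{1-(1-\lambda')\beta}$. We
claim that for $D'\subset D$,
\begin{equation}\label{eq:basic}
\int_{\E\subset D'}e^{4\kappa|\E|}\,dw\leq e^{|T|}(1+\epsilon)^{|D'|}.
\end{equation}
An excited edge either belongs to $\eta(s)$ or is toggled at some time. So
$|\E|\leq|\eta(s)|+4dJ+|T|$ for every $s$. Average this over $s$, and write
$dw'=(\lambda')^Je^{-\lambda'\int|\eta|}dt_1\cdots dt_J$. By Jensen's inequality,
$$
e^{4\kappa|\E|}dw\leq e^{|T|}\,\epsilon^{\frac1\beta\int_0^\beta|\eta(s)|ds}\,dw'
\leq e^{|T|}\,\frac1\beta\int_0^\beta\epsilon^{|\eta(s)|}ds\ dw' .
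$$
Given $s$ and $\eta(s)$, the measure $w'$ has mass at most $1$. Indeed it is a
restriction of the law of the Markov process, started at time $s$, in which each
edge of $\eta$ jumps at rate $\lambda'$. Summing over $\eta(s)\subset D'$ proves
\eqref{eq:basic}. If $T=\emptyset$ and $\E\neq\emptyset$, then $\eta(s)$ is never
empty. For such records we may subtract $1$ from the right side.

Now partition the lattice into boxes with sides between $L$ and $2L$, and assign
each edge to the box of its lower end point. A connected set $\gamma$ meets a
connected family of at most $C_d(1+|\gamma|/L)$ boxes. There are at most
$e^{C_dm}$ connected families of $m$ boxes which contain a given box. Fix $L$
with $\kappa L/C_d\geq C_d+2$. Let $\beta$ be so large that
$\epsilon':=d(2L)^d\epsilon\leq1$.

For (a), sum \eqref{eq:basic} over the family of boxes met by $\gamma$. We get
$$
\sum_{\gamma\ni e}z(\gamma)e^{2\kappa|\gamma|}\leq
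e^{2\kappa L}\sum_{m\geq1}e^{C_dm-2\kappa Lm/C_d}\big(e^{\epsilon'm}-1\big),
$$
which tends to zero with $\epsilon'$.

For (b), let $\mathcal M$ be the family of boxes met by $\E$. Let
$k(\mathcal M)$ be the number of its components which contain no edge of $T$. Then
$|\mathcal M|\leq C_d(|T|+2|\E|/L)$ and $Kk(\mathcal M)\leq|\E|$. We apply these
bounds to $e^{-2\kappa|\E|}$ and $e^{-\kappa|\E|}$ respectively, and use
\eqref{eq:basic}. The integral is then at most
$$
e^{(1+\kappa L)|T|}\sum_{\mathcal M}e^{-(C_d+1)|\mathcal M|-\kappa Kk(\mathcal M)}
\leq e^{(1+\kappa L)|T|}\,2^{|T|}\exp\big(|D|e^{-\kappa K}\big).
$$
In the last step we summed over each component of $\mathcal M$ separately.
\end{proof}

\subsection{Small contours}

Put $K=(\log N)^2$. A contour on the torus is \emph{small} if it has at most $K$
edges, and \emph{large} otherwise. Let $\sigma^L$ be the history obtained by
erasing all the small contours. For a set of edges $G$, let $\Xi_N(G)$ be the
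partition function of the families of small contours which are adjacent neither
to each other nor to $G$. Write $\Xi_N=\Xi_N(\emptyset)$ and
$p_N(G)=\Xi_N(G)/\Xi_N$. Then $p_N$ is decreasing in $G$, and
\begin{equation}\label{eq:dec}
Z_N=\Xi_N\int p_N\big(\E(\sigma^L)\big)\,dw(\sigma^L).
\end{equation}
The two constant histories contribute $2\Xi_N$. A record comes from at most two
histories, so Lemma \ref{lem:peierls}(b) with $T=\emptyset$ gives, for large $N$,
\begin{equation}\label{eq:tight}
Z_N=(2+o(1))\,\Xi_N,\qquad
\mathbb P\big(|\E(\sigma^L)|>aN^{d-1}\big)\leq2e^{-\kappa aN^{d-1}} .
\end{equation}

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form.
Suppose that, for every $\gamma$, the sum of
$|z(\gamma')|e^{2\kappa|\gamma'|}$ over $\gamma'$ adjacent to $\gamma$ is at most
$\kappa|\gamma|$. Then the logarithm of the partition function of any finite set
of allowed supports is a sum of terms $\varphi(\mathcal C)$. The sum runs over the
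clusters $\mathcal C$, which are the connected sets of allowed supports. Each term
depends only on the activities in $\mathcal C$. For each edge $e$,
\begin{equation}\label{eq:kp}
\sum_{\mathcal C\text{ adjacent to }e}|\varphi(\mathcal C)|\,
e^{\kappa|\mathcal C|}\leq\kappa,\qquad
|\mathcal C|=\sum_{\gamma\in\mathcal C}|\gamma| .
\end{equation}
We fix $\beta_0\geq1$ so that Lemma \ref{lem:peierls}(b) holds and, by part (a),
so does this hypothesis.

For a finite set $G$ of edges of $\Z^d$, define
$p(G)=\exp(-\sum\varphi(\mathcal C))$, summed over all clusters in $\Z^d$ adjacent
to $G$. From \eqref{eq:kp},
\begin{equation}\label{eq:lip}
p(G)\geq e^{-\kappa|G|},\qquad p_N(G\cup G')\geq e^{-\kappa|G'|}p_N(G).
\end{equation}
Suppose that the sets $G_i$ have diameter at most $N/4$, and that $G_i$ is at
distance $\delta_i\geq6$ from the others. Then
\begin{equation}\label{eq:fact}
\Big|\log p_N\Big(\bigcup_iG_i\Big)-\sum_i\log p(G_i)\Big|
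\leq\sum_i|G_i|\,e^{-\kappa\min(\delta_i/3,K)} .
\end{equation}
Indeed, a cluster has diameter less than $2|\mathcal C|$. So a cluster adjacent to
$G_i$ with $|\mathcal C|<\min(\delta_i/3,K)$ contributes equally to both terms.

\begin{lemma}\label{lem:lln}
There is $m^*>0$ with the following property. Fix $a,\epsilon>0$, and let $N$ be
large. Let $|G|\leq aN^{d-1}$, and let $\chi$ be a configuration whose unsatisfied
edges lie in $G$. Draw small contours from the gas $\Xi_N(G)$, and put
$\xi=\prod_\gamma s^\gamma(t)$ for a fixed $t$. Then
$\dist(\chi\xi,m^*\chi)\leq\epsilon$, except with probability
$\exp(-N^{d-1/2})$.
\end{lemma}

\begin{proof}
By invariance under rotations of time we may take $t=0$. Let $\varphi^x$ be the
cluster terms for the signed activities $\int s^\gamma_x(0)\,dw$. They also obey
\eqref{eq:kp}. They differ from $\varphi$ only if $x$ lies in the smallest box
containing $\mathcal C$. Thus
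$m^*=\exp\sum_{\mathcal C}(\varphi^0(\mathcal C)-\varphi(\mathcal C))$, summed over
$\Z^d$, converges and is positive.

Pack the torus with blocks of side $\lfloor N^{1/4d}\rfloor$, and discard those
which contain an end point of an edge of $G$. The remaining blocks cover all but
$o(N^d)$ sites, and $\chi$ is constant on each. The core of a block consists of its
sites at distance at least $10K$ from its complement. On the core, $\xi$ depends
only on the contours contained in the block.

Condition on all the other contours, and let $x$ be in the core. The mean of
$\xi_x$ is a ratio of two partition functions. All clusters with
$|\mathcal C|\leq K$ which involve $x$ are allowed, and the others contribute
$o(1)$. So the mean is $m^*+o(1)$. In the same way the mean of $\xi_x\xi_y$ is
$(m^*)^2+o(1)$ for $x,y$ in the core with $|x-y|\geq10K$. By Chebyshev's
inequality, the average of $\xi$ over the core is within $\epsilon/4$ of $m^*$,
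except with conditional probability $o(1)$. The exceptional blocks are therefore
dominated by independent events of probability $o(1)$. There are at least
$N^{d-1/4}/2$ blocks, so the probability that a fraction $\epsilon/8$ of them are
exceptional is less than $\exp(-N^{d-1/2})$.
\end{proof}

\section{Surface tension and large deviations}

Our next goal is to define $\tau_\beta$ and to prove Theorem \ref{thm:ldp}.

\subsection{Open pieces of interface}\label{sec:def}

For a unit vector $\nu$, let $Q(y,\nu,r)$ be a closed cube with center $y$, side
$r$, and two faces orthogonal to $\nu$. We fix one such orientation for each pair
$\pm\nu$. For an integer $\ell$, let $Q_\ell=Q(0,\nu,\ell)\cap\Z^d$. Let
$\partial Q_\ell$ be the set of its sites within distance $2$ of its complement.
An edge is \emph{internal} if both its end points lie in $Q_\ell$. The flat
interface $\sigma^\nu$ is $+1$ where $x\cdot\nu\geq0$, and $-1$ elsewhere.

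For $B\subset\partial Q_\ell$, a \emph{$B$-piece} is a history on $Q_\ell$, with
reservoirs at $B$, such that:
\begin{enumerate}
\item[(i)] $\sigma_x(t)=\sigma^\nu_x$ for all $x\in\partial Q_\ell\setminus B$ and
all $t$;
\item[(ii)] every component of $\E$ has an end point in $B$.
\end{enumerate}
Let $Y_\ell(B)=\int p(\E)\,dw$, integrated over the $B$-pieces. Define
$$
\tau^\theta(\nu)=\liminf_{\ell\to\infty}\ -\frac1{\beta\ell^{d-1}}
\log\max_{|B|\leq\theta\ell^{d-1}}Y_\ell(B),\qquad
\tau(\nu)=\lim_{\theta\downarrow0}\tau^\theta(\nu).
$$
The last limit is increasing. Only $O(\ell^{d-2})$ sites of $\partial Q_\ell$ lie
within distance $2$ of the plane $\nu^\perp$. Adding them to $B$ and flipping all
spins shows that $\tau(-\nu)=\tau(\nu)$. If $B$ consists of just these sites, the
constant history $\sigma^\nu$ is a $B$-piece, because the flat interface has no
finite component. With \eqref{eq:lip}, this shows that $\tau$ is bounded above.

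For $u\in\Omega$ and $\rho>0$, put
$$
c_N(u,\rho)=-\frac1{\beta N^{d-1}}\log\mu_N\big(\dist(\sigma,u)<\rho\big),
$$
and
\begin{equation}\label{eq:I}
\I_-(u)=\sup_\rho\liminf_Nc_N(u,\rho),\qquad
\I_+(u)=\sup_\rho\limsup_Nc_N(u,\rho).
\end{equation}
Both functions are lower semicontinuous, and $\I_-\leq\I_+$. Since $\Omega$ is
compact, Theorem \ref{thm:ldp} will follow once we show that both equal
\eqref{eq:rate}; see \cite[Theorem 4.1.11]{DZ}.

\begin{prop}\label{prop:three}
\begin{enumerate}
\item[(1)] If $\I_-(u)<\infty$, then $u=m^*\chi_A$ with $\Per(A)\leq C\,\I_-(u)$.
\item[(2)] If $A$ is a polyhedron, then $\I_+(m^*\chi_A)\leq\F_\tau(A)$.
\item[(3)] There is $c_1=c_1(d)>0$ such that the following holds. Let
$Q(y_i,\nu_i,r_i)$ be finitely many disjoint cubes in $\T$, of diameter less than
$1/5$. Let $0<\theta_i<1/2$, and suppose that $\tau^{\theta_i}(\nu_i)\geq0$ and
$$
\int_{Q(y_i,\nu_i,r_i)}\big|\chi_A(y)-\operatorname{sgn}((y-y_i)\cdot\nu_i)\big|\,dy
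\leq c_1\theta_i^2r_i^d .
$$
Then
$$
\I_-(m^*\chi_A)\geq\sum_ir_i^{d-1}
\Big((1-\theta_i)^{d-1}\tau^{\theta_i}(\nu_i)-C\sqrt{\theta_i}\Big).
$$
\end{enumerate}
\end{prop}

Part (1) is immediate. The set $\Omega_a=\{\chi_A:\Per(A)\leq a\}$ is compact in
$L^1$. If $|\E(\sigma^L)|\leq aN^{d-1}$, then $\sigma^L(0)\in\Omega_a$. By
\eqref{eq:tight} and Lemma \ref{lem:lln}, it follows that
$\I_-(u)\geq\kappa a/\beta$ for $u\notin m^*\Omega_a$. The other two parts are
proved in the next two subsections.

\subsection{Gluing}\label{sec:glue}

\begin{lemma}\label{lem:glue}
For every polyhedron $A\subset\T$ and every continuous $F:\Omega\to\R$,
$$
\liminf_{N\to\infty}\frac1{\beta N^{d-1}}\log
\frac{\Tr e^{-\beta(H_N+N^{d-1}F)}}{Z_N}\geq-\F_\tau(A)-F(m^*\chi_A).
$$
\end{lemma}

\begin{proof}
Let the faces of $A$ have outer normals $\nu_j$ and areas $a_j$. Take
$t_j>\tau(\nu_j)$ and $\theta>0$. There are arbitrarily large $\ell_j$, and sets
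$B_j$ with $|B_j|\leq\theta\ell_j^{d-1}$, such that
$Y_{\ell_j}(B_j)\geq\exp(-\beta t_j\ell_j^{d-1})$. We fix them, with $\ell_j$ large
in terms of $\theta$, and let $N\to\infty$. In this proof $C$ may depend on $A$ and
the $t_j$, but not on $\theta$ or the $\ell_j$.

On the $j$th face of $NA$, draw a square grid of spacing $(1+\theta)\ell_j$,
parallel to the sides of $Q_{\ell_j}$. Discard the grid points within $\sqrt N$ of
another face. Round the others to lattice points, and center a translate of
$Q_{\ell_j}$ at each. These cubes are at distance at least $c\theta\ell_j$ from
each other, and they cover all but a fraction $O(\theta)$ of the face.

Let $\mathbf B$ consist of the translates of the $B_j$, together with all sites
within distance $C_d$ of $\partial(NA)$ which lie in none of the sets
$Q\setminus\partial Q$, where $Q$ runs over the cubes. Then
$|\mathbf B|\leq C\theta N^{d-1}$.

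Choose a $B_j$-piece in each cube, and give every other site $x$ the constant spin
$\chi_A(x/N)$. The result is a history $\chi(t)$ for $H_N^{\mathbf B}$. By (i),
every excited edge which is not internal to a cube has an end point in
$\mathbf B$. Hence the weight of $\chi$ is at least $e^{-2d\beta|\mathbf B|}$ times
the product of the weights of the pieces. By (ii), every contour of $\chi$ has an
end point in $\mathbf B$.

Let $G$ be the union of $\E(\chi)$ and the edges with an end point in
$\mathbf B$. Insert any family of small contours not adjacent to $G$. Different
choices give different histories, since $\chi$ is recovered by erasing the
contours with no end point in $\mathbf B$. Let $G_i$ be the excited sets of the
pieces. For large $\ell_j$ and $N$, \eqref{eq:lip} and \eqref{eq:fact} give
$$
\Xi_N(G)\geq e^{-C\theta N^{d-1}}\,\Xi_N\prod_ip(G_i).
$$
Since the $\ell_j$ are fixed, $|G|=O(N^{d-1})$, and $\chi(t)\to\chi_A$ in $L^1$
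uniformly. By Lemma \ref{lem:lln}, the average of $F(\sigma(t))$ over the inserted
contours tends to $F(m^*\chi_A)$, uniformly in $\chi$ and $t$. We now apply
Jensen's inequality to this average in \eqref{eq:dyson}, and integrate over the
pieces. This yields
$$
\Tr e^{-\beta(H^{\mathbf B}_N+N^{d-1}F)}\geq\Xi_N
\exp\Big(-\beta N^{d-1}\Big[\sum_jt_ja_j+F(m^*\chi_A)+C\theta+o(1)\Big]\Big).
$$

It remains to remove the reservoirs. We have
$\|H_N^{\mathbf B}-H_N\|\leq2d|\mathbf B|$. By the min-max principle, replacing
$H_N^{\mathbf B}$ by $H_N$ changes the trace by a factor of at most
$e^{2d\beta|\mathbf B|}$. Finally use \eqref{eq:tight}, and let $\theta\to0$ and
$t_j\to\tau(\nu_j)$.
\end{proof}

To obtain part (2), take $F=R\min(1,\rho^{-1}\dist(\cdot,m^*\chi_A))$ with $R$
large. By the Golden--Thompson inequality, the ratio in the lemma is at most
$$
\int e^{-\beta N^{d-1}F}d\mu_N\leq
\mu_N\big(\dist(\sigma,m^*\chi_A)<\rho\big)+e^{-\beta RN^{d-1}} .
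$$

\subsection{Cutting}\label{sec:cut}

We turn to part (3). Fix $a$ large and $\delta$ small. On $\Omega_a$, the metric
$\dist$ and the $L^1$ norm define the same topology. By \eqref{eq:tight} and Lemma
\ref{lem:lln}, it is therefore enough to bound the probability that
\begin{equation}\label{eq:event}
|\E(\sigma^L)|\leq aN^{d-1}\quad\text{and}\quad
\|\sigma^L(0)-\chi_A\|_1\leq\delta,
\end{equation}
by a bound whose exponential rate does not depend on $a$.

\emph{Choice of the sections.} Center the cubes $Q_\ell$ and the flat interface
for $\nu_i$ at a lattice point nearest to $Ny_i$. Call a site of
$NQ(y_i,\nu_i,r_i)$ \emph{bad} if it is an end point of an edge of
$\E(\sigma^L)$, or if $\sigma^L(0)$ differs there from the flat interface. For
small $\delta$ and large $N$, there are at most $c_1\theta_i^2(r_iN)^d$ bad sites.
Each site lies in at most $C_d$ of the layers $\partial Q_\ell$. If $c_1$ is small,
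there is thus an integer
$$
\ell_i\in\big[(1-\theta_i)r_iN,\,(1-\theta_i/2)r_iN\big]
$$
for which the set $B_i$ of bad sites in $\partial Q_{\ell_i}$ has at most
$\theta_i\ell_i^{d-1}$ elements. The number of possible pairs $(\ell_i,B_i)$ is at
most $\exp(C\sqrt{\theta_i}(r_iN)^{d-1})$. We fix these pairs, and write
$Q^i=Q_{\ell_i}$ and $B=\bigcup_iB_i$.

\emph{The pieces.} Erase from $\sigma^L$ those contours which consist of internal
edges of one $Q^i$ and have no end point in $B_i$. By Lemma
\ref{lem:peierls}(a), summing over them costs a factor $1+o(1)$. Such a contour has
no end point in $\partial Q^i$. Each site of $\partial Q^i$ can be joined to
infinity without entering $Q^i\setminus\partial Q^i$, so its spin is unchanged.
Call the new history $\sigma'$.

The restriction of $\sigma'$ to $Q^i$ is a $B_i$-piece. Indeed, an exchange across
an edge leaving $Q^i$ appears as a flip at a site of $B_i$. Condition (i) holds by
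the definition of $B_i$. For (ii), consider a component of the excited internal
edges. If it is a whole contour, it has an end point in $B_i$, since it was not
erased. Otherwise it is adjacent to an edge which is not internal. It then has an
end point in $\partial Q^i$, and this site is bad.

\emph{The remainder.} Let $D$ be the set of edges with no end point in any $Q^i$.
Let $T$ be the set of edges of $D$ with an end point within distance $2$ of $B$.
Given the exchanges across the edges leaving the cubes, $\sigma'$ defines a record
on $D$ whose prescribed moves are in $T$. A component of its excited set is either
a whole large contour, or is adjacent to an excited edge with an end point in $B$.
In the second case it meets $T$. By Lemma \ref{lem:peierls}(b), all these records
together have weight at most $\exp(C|B|+o(1))$.

\emph{The bound.} The history $\sigma'$ is determined by the pieces, the record on
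$D$, the edge used by each flip, and the values of $\eta(0)$ on the edges leaving
the cubes. Each flip has at most $2d$ possible edges, and this factor is already
part of the weight of a piece. There are at most $2^{2d|B|}$ choices for the values
of $\eta(0)$. The remaining factor in the weight of $\sigma'$ comes from the
unsatisfied edges leaving the cubes, and is at most $1$. If $G_i$ is the excited
set of the $i$th piece, then monotonicity and \eqref{eq:fact} give
$$
p_N\big(\E(\sigma^L)\big)\leq p_N\Big(\bigcup_iG_i\Big)\leq(1+o(1))\prod_ip(G_i).
$$
By \eqref{eq:dec}, the probability of \eqref{eq:event} with the given pairs is at
most
$$
e^{C|B|+o(1)}\prod_iY_{\ell_i}(B_i).
$$
Summing over the pairs $(\ell_i,B_i)$ proves part (3). \qed

\subsection{Proof of Theorem \ref{thm:ldp}}\label{sec:geom}

We use only Proposition \ref{prop:three}, the lower semicontinuity of $\I_\pm$, and
the facts that $\tau$ is even, bounded above, and the increasing limit of
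$\tau^\theta$. For the properties of sets of finite perimeter, see \cite{Ma}.

First apply (1) and (2) to a thin rectangular plate with normal $\nu$, and let its
thickness tend to zero. This gives $\tau(\nu)\geq c>0$.

Next, suppose that $\tau(\nu_A)$ is measurable on $\partial^*A$. We claim that
\begin{equation}\label{eq:low}
\I_-(m^*\chi_A)\geq\F_\tau(A).
\end{equation}
Fix $\epsilon>0$. For $y\in\partial^*A$ with normal $\nu$, choose $\theta$ so that
$$
(1-\theta)^{d-1}\tau^\theta(\nu)-C\sqrt\theta\geq(1-\epsilon)\tau(\nu).
$$
We use De Giorgi's blow-up theorem and the Lebesgue differentiation theorem. They
show that, for almost every such $y$, all small cubes $Q=Q(y,\nu,r)$ satisfy the
hypothesis of (3), and
$$
\Big|\int_{Q\cap\partial^*A}\tau(\nu_A)\,d\mathcal H^{d-1}-\tau(\nu)r^{d-1}\Big|
\leq\epsilon\,\tau(\nu)r^{d-1}.
$$
In particular $\sum r^{d-1}$ is finite for any disjoint family of them. By Vitali's
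theorem for Hausdorff measure \cite[Theorem 1.10]{Fa}, some disjoint family covers
almost all of $\partial^*A$. Apply (3) to its finite subfamilies and let
$\epsilon\to0$. This proves \eqref{eq:low}.

For polyhedra we now have $\I_\pm(m^*\chi_A)=\F_\tau(A)$. So $\F_\tau$ is lower
semicontinuous on polyhedra. Extend $\tau$ homogeneously to $\R^d$, and write a
unit vector as $\nu=\xi_1+\xi_2$ with $\xi_1,\xi_2$ linearly independent. Cover a
square in a face of normal $\nu$ with thin triangular prisms, whose two exposed
long sides have normals along $\xi_1$ and $\xi_2$. As the prisms shrink, the
polyhedra converge and the total area of the triangular ends tends to zero. The
cost per unit area of the square tends to $\tau(\xi_1)+\tau(\xi_2)$. Hence
$\tau(\nu)\leq\tau(\xi_1)+\tau(\xi_2)$, and $\tau$ is a norm.

In particular $\tau$ is continuous, so \eqref{eq:low} holds for every set of finite
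perimeter. Every such set is an $L^1$ limit of polyhedra $A_k$ with
$\Per(A_k)\to\Per(A)$. By Reshetnyak's continuity theorem,
$\F_\tau(A_k)\to\F_\tau(A)$. Thus (2) extends to all sets of finite perimeter, and
so does Lemma \ref{lem:glue}. Together with (1), this gives $\I_-=\I_+=\I$. \qed

\section{Droplets at fixed magnetization}

To prove Theorem \ref{thm:can} we must fix the magnetization exactly. We do this
inside one small cube, where a rough bound is enough. Write
$Z_U=\Tr e^{-\beta H_U}$, and $Z_U[M]$ for the trace over the sector
$\sum_{x\in U}\sigma_x=M$. By \eqref{eq:h}, removing $k$ edges increases such
traces by a factor between $1$ and $e^{2\beta k}$. In this section the constants
may depend on $\beta$.

\begin{lemma}\label{lem:rough}
Let $c_0=m^*/4$, and let $U$ be a lattice cube whose side $s$ is a power of $2$.
If $|M|\leq c_0s^d$ and $M\equiv s^d\pmod2$, then
$Z_U[M]\geq e^{-Cs^{d-1}}Z_U$.
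\end{lemma}

\begin{proof}
The rate function vanishes only at $\pm m^*$. So a torus of large side $s'$ has a
sector $M'\geq m^*(s')^d/2$ of probability at least $c(s')^{-d}$. Cutting the torus
open, a cube $U'$ of side $s'$ satisfies
$Z_{U'}[\pm M']\geq e^{-C(s')^{d-1}}Z_{U'}$.

Fix $b$ with $2^{-(b-1)d}\leq c_0$. Cut $U$ into one cube of side $s/2$ and a
bounded number of cubes of side $s'=2^{-b}s$. The latter fill at least three
quarters of $U$. We can therefore give them magnetizations $\pm M'$ whose sum is
within $M'\leq c_0(s/2)^d$ of $M$. The difference is put into the cube of side
$s/2$, by induction. The cost of this step is $e^{-Cs^{d-1}}$, and the exponents
form a geometric series. For bounded $s$ the claim is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:can}]
Put $M_N=N^d-2n$, so that $M_N/N^d\to m^*(1-2v)$. Let
$\chi_A\in\mathcal D_\tau(v)$, and let $\vartheta>0$ be small. Choose a power of two
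$s\in[\vartheta N,2\vartheta N)$. Along a subsequence, $s/N$ converges. Both $A$ and
its complement have points of density, so by continuity there is a cube
$\hat U\subset\T$, of side $\lim s/N$, which is half filled by $A$. Let $U$ be a
lattice cube of side $s$ with $U/N\to\hat U$.

Apply Lemma \ref{lem:glue} to $A$ and
$F(u)=R\,|\int_{\T\setminus\hat U}(u-m^*\chi_A)|$. Up to a uniform error $o(1)$,
$$
F(\sigma)=RN^{-d}\Big|\sum_{x\notin U}\sigma_x-M_N\Big| .
$$
This operator commutes with the Hamiltonian once the edges between $U$ and its
complement $U^c$ are removed. Hence for some $M$,
$$
Z_U\,Z_{U^c}[M]\,e^{-\beta R|M-M_N|/N}\geq
Z_N\,e^{-\beta N^{d-1}(f_\tau(v)+o(1))}.
$$
Since $Z_UZ_{U^c}\leq e^{Cs^{d-1}}Z_N$, we must have $|M-M_N|\leq CN^d/R$. This is
at most $c_0s^d$ if $R$ is large. Lemma \ref{lem:rough} now gives
$$
Z_N(n)\geq e^{-Cs^{d-1}}Z_{U^c}[M]\,Z_U[M_N-M]
\geq Z_N\,e^{-\beta N^{d-1}(f_\tau(v)+C\vartheta^{d-1}+o(1))}.
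$$
Every subsequence has a further subsequence of this kind, and $\vartheta$ is
arbitrary. This proves the lower bound on $Z_N(n)/Z_N$.

For the rest, apply the large deviation upper bound to the closed sets
$\{|\int u-m^*(1-2v)|\leq\delta\}$, with and without the further condition
$\dist(u,m^*\mathcal D_\tau(v))\geq\epsilon$. Let $\delta\to0$. By compactness and
lower semicontinuity, the infimum of $\I$ tends to $f_\tau(v)$ without the
condition, and to a strictly larger value with it.
\end{proof}

\begin{lemma}\label{lem:torus}
For any norm $\tau$ and all small $v$, the minimizers for $f_\tau(v)$ are the
translates of the Wulff shape of volume $v$.
\end{lemma}

\begin{proof}
Let $A$ be a minimizer. For small $v$ the Wulff shape fits in $\T$, so
$\F_\tau(A)\leq w_\tau v^{1-1/d}$. Let $U_s$ be the $s$-neighborhood of the $d$
coordinate planes through a point, and put $V(s)=|A\cap U_s|$. Given $s_0$, we can
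choose the point by averaging so that $V(s_0)\leq2ds_0v$. For almost every
$s<s_0$,
$$
\F_\tau(A\setminus U_s)+\F_\tau(A\cap U_s)\leq\F_\tau(A)+CV'(s).
$$
The set $A\setminus U_s$ lifts to $\R^d$. By \eqref{eq:wulff}, the first term is at
least $w_\tau v^{1-1/d}-w_\tau v^{-1/d}V$. By the isoperimetric inequality on $\T$,
the second is at least $cV^{1-1/d}$. Therefore
$$
cV^{1-1/d}\leq CV'+w_\tau(2ds_0)^{1/d}V^{1-1/d}.
$$
Fix $s_0$ small. Then $(V^{1/d})'\geq c'>0$ wherever $V>0$. For small $v$ this
forces $V(s_0/2)=0$. So $A$ lifts to $\R^d$, and the Wulff theorem applies.
\end{proof}

\section{Droplet energies in the ground state}\label{sec:gs}

At zero temperature no contours are needed. Call a density matrix $\omega$ on
$Q_\ell$ \emph{$\theta$-admissible} if the expected number of
$x\in\partial Q_\ell$ with $\sigma_x\neq\sigma^\nu_x$ is at most
$\theta\ell^{d-1}$. Define
$$
\tau^\theta(\nu)=\liminf_{\ell\to\infty}\ \ell^{1-d}
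\min_{\omega\ \theta\text{-admissible}}\Tr\omega H_{Q_\ell},\qquad
\tau(\nu)=\lim_{\theta\downarrow0}\tau^\theta(\nu).
$$
As before, $\tau$ is even. The state $\sigma^\nu$ shows that
$\tau(\nu)\leq|\nu|_1$. Let $N^{d-1}c_N(u,\rho)$ now be the least energy of a unit
vector supported on the configurations with $\dist(\sigma,u)<\rho$. Define $\I_\pm$
by \eqref{eq:I}.

\begin{prop}\label{prop:zero}
With these definitions and $m^*=1$, Proposition \ref{prop:three} holds. Hence
$\tau$ is a norm, and $\I_-=\I_+=\I$.
\end{prop}

\begin{proof}
By \eqref{eq:h}, a state of energy at most $aN^{d-1}$ has at most
$aN^{d-1}/(1-\lambda)$ unsatisfied edges on average. This and the compactness of
$\Omega_{a/(1-\lambda)}$ give (1).

For (2), use the packing of Section \ref{sec:glue}. Put a minimizing admissible
state in each cube, and the spins $\chi_A(x/N)$ elsewhere. By \eqref{eq:h}, the
edges which are not internal to a cube contribute at most $C\theta N^{d-1}$ to the
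energy. So there is a unit vector of energy at most
$(\sum_jt_ja_j+C\theta)N^{d-1}$, supported on configurations which agree with
$\chi_A$ outside the cubes.

For (3), take a state of energy at most $aN^{d-1}$, supported within distance
$\rho$ of $\chi_A$. By Markov's inequality, $\sigma\in\Omega_{a'}$ except with
probability $Ca/a'$. So the mean of $\|\sigma-\chi_A\|_1$ is as small as we wish if
$\rho$ is small. As in Section \ref{sec:cut}, we can choose $\ell_i$ so that the
reduced state on $Q_{\ell_i}$ is $\theta_i$-admissible. We then drop the
interactions which are not internal to these cubes, since they are nonnegative.

The last sentence follows by the argument of Section \ref{sec:geom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
We begin with the torus. A minimizer for $f_\tau(v)$ can be approximated, in $L^1$
and in $\F_\tau$, by polyhedra $A$ of volume exactly $v$. (Correct the volume by
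taking the union or difference with a small cube.) The vector constructed for (2)
can be chosen with a definite number $k$ of down spins, and then $k-n=o(N^d)$.
Reverse $|k-n|$ spins, in a nearly cubic set lying well inside $NA$ or its
complement. This corrects the number at a cost $o(N^{d-1})$. Thus
$\limsup N^{1-d}E_N(n)\leq f_\tau(v)$.

For the converse, fix $\epsilon,\delta>0$. There is $c_\epsilon>0$ such that
$\I\geq f_\tau(v)+c_\epsilon$ at those points of the compact set
$\{\int u=1-2v\}$ which are at distance at least $\epsilon/2$ from
$\mathcal D_\tau(v)$. Cover this compact set by finitely many balls with centers
$u_j$ in it and radii $\rho_j<\epsilon/2$. By Proposition \ref{prop:zero} we can
arrange that, for large $N$,
$$
c_N(u_j,\rho_j)\geq\min\big(\I(u_j),f_\tau(v)+c_\epsilon\big)-\delta .
$$
Take Lipschitz functions $\zeta_j$, supported in these balls, with
$\sum_j\zeta_j^2=1$ near the compact set. An exchange changes each $\zeta_j$ by
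$O(N^{-d})$. So for a unit vector $\psi$ in the sector, the IMS localization formula
gives
$$
(\psi,H_N\psi)=\sum_j(\zeta_j\psi,H_N\zeta_j\psi)+O(N^{-d}).
$$
It follows that
$$
N^{1-d}(\psi,H_N\psi)\geq f_\tau(v)-\delta-o(1)+c_\epsilon
\sum_{\sigma:\,\dist(\sigma,\mathcal D_\tau(v))\geq\epsilon}|\psi(\sigma)|^2 .
$$
This proves both statements about the torus.

Now consider $\Z^d$. Fix $v\leq\min(v_0,1/2)$, and let
$N=\lceil(n/v)^{1/d}\rceil$. Given a state with $n$ down spins, we can place a grid
of mesh $N$ so that the expected number of down spins on the faces of its cells is
at most $2dn/N$. By \eqref{eq:h}, reconnecting the edges at those faces raises the
energy by at most $Cn/N$. In this way we may open a torus into a cube in $\Z^d$, or
close each cell of $\Z^d$ into a torus. Hence
$$
\min_{\sum n_j=n}\sum_jE_N(n_j)-\frac{Cn}N\leq E(n)\leq E_N(n)+\frac{Cn}N .
$$
We claim that $E_N(n_j)\geq(w_\tau-o(1))\,n_jn^{-1/d}$, uniformly in $n_j\leq n$.
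For $n_j\leq\epsilon n$ with $\epsilon$ small, this follows from
$E_N(n_j)\geq cn_j^{1-1/d}$, a consequence of \eqref{eq:h} and the isoperimetric
inequality. For $n_j\geq\epsilon n$, it follows from the result for the torus and
Lemma \ref{lem:torus}. Since $n/N\leq v^{1/d}n^{1-1/d}$, letting $n\to\infty$ and
then $v\to0$ completes the proof.
\end{proof}

\appendix
\section{Results for the ground state tension}

Here we prove Theorem \ref{thm:tau}, using the product ground states of
\cite{ASW,GW}. Write $P_{x,i}$ and $X_{x,i}$ for the operators on the edge
$\{x,x+e_i\}$. For $k\in\R^d$, let
$$
H^k=\sum\big(\cosh k_i\,P_{x,i}-X_{x,i}\big),
$$
summed over the internal edges of $Q_\ell$. Let $\tau[k]$ be defined as in Section
\ref{sec:gs}, with $H^k$ in place of $H_{Q_\ell}$. A $2\times2$ computation shows
that
$$
\cosh k_i\,P_{x,i}-X_{x,i}-\tfrac12\sinh k_i\,(\sigma_{x+e_i}-\sigma_x)\geq0,
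$$
and that this operator annihilates the product vector
$$
\phi^k=\bigotimes_x\big(e^{k\cdot x/2}|+\rangle+e^{-k\cdot x/2}|-\rangle\big).
$$
The sum of $\frac12(\sigma_{x+e_i}-\sigma_x)$ over $x$ telescopes along lattice
lines. In a $\theta$-admissible state its mean is
$\ell^{d-1}(\nu_i+O(\theta)+o(1))$. For $k=t\nu$ with $t>0$, the normalized vector
$\phi^k$ is admissible when $\ell$ is large. Therefore
\begin{equation}\label{eq:bog}
\tau[k](\nu)\geq\sum_i\nu_i\sinh k_i,\qquad\text{with equality if }k=t\nu .
\end{equation}
If $\cosh k_i=\Delta$ for all $i$, then $H_{Q_\ell}=\lambda H^k$ and
$\lambda|\sinh k_i|=\alpha$. Choosing the signs of the $k_i$ to be those of the
$\nu_i$ proves $\tau_\infty(\nu)\geq\alpha|\nu|_1$, with equality on the diagonals.

For the limit $\Delta\to1$, we redistribute the anisotropy among the coordinate
directions. Put $g=\Delta-1$, and choose $k=t\nu$ so that the numbers
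$g_i=\cosh k_i-1$ have sum $dg$. Then $t=\sqrt{2dg}\,(1+O(g))$, and
\begin{equation}\label{eq:redis}
\Delta H_{Q_\ell}-H^k=\sum_i(g-g_i)\sum_x\big(P_{x,i}-P_{x,1}\big)+\mathcal R .
\end{equation}
Here $x$ runs over the sites for which all the edges $\{x,x+e_i\}$ are internal.
The remainder $\mathcal R$ involves only projections $P_e$ on edges within
$\partial Q_\ell$. Its mean in a $\theta$-admissible state is
$(O(\theta)+o(1))\ell^{d-1}$.

Let $\pi_{yz}$ be the transposition of two spins, so that $1-\pi_{xy}=P_e-X_e$ for
an edge $e=\{x,y\}$. Take $y=x+e_i$ and $z=x+e_1$ with $i\neq1$. Put
$\Pi=(1-\pi_{yz})/2$ and $O=P_{x,i}-P_{x,1}$. Since $O$ anticommutes with
$\pi_{yz}$, we have $O=\Pi O+O\Pi$. Hence
$$
\pm O\leq g^{-1/2}\Pi+g^{1/2}O^2 .
$$
Now $O^2\leq P_{x,i}+P_{x,1}$. Also $\pi_{yz}=\pi_{xy}\pi_{xz}\pi_{xy}$, which gives
$\Pi\leq C[(1-\pi_{xy})+(1-\pi_{xz})]$. Since $|g-g_i|\leq dg$, the double sum in
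\eqref{eq:redis} lies between plus and minus
$$
C\sqrt g\,\sum_e\big[(P_e-X_e)+gP_e\big]=C\sqrt g\,\Delta H_{Q_\ell}.
$$
Together with \eqref{eq:bog}, this yields
$$
\Delta\,\tau_\infty(\nu)=\big(1+O(\sqrt g)\big)\sum_i\nu_i\sinh(t\nu_i)
=\big(1+O(\sqrt g)\big)\sqrt{2dg}\,,
$$
which is the last assertion of Theorem \ref{thm:tau}. \qed

\end{document}
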